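# Effective very ampleness of the augmented Hodge line bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Phi:B\to\Gamma\backslash D$ be a period map, and let $\hat\wp^0$ be the Baily–Borel type completion of its Stein factorization proposed by Green, Griffiths, Laza and Robles. The augmented Hodge line bundle is now known to be ample on $\hat\wp^0$. We show that a power bounded polynomially in the logarithmic volume of $B$ is very ample on all of $\hat\wp^0$, including the boundary. The exponent depends only on $\dim B$, and for neat monodromy the bound is also polynomial in the rank. Any such bound must grow at least linearly with the volume. We also show that the proposed completion $\overline\wp^0$ of the period image itself need not be Hausdorff, so the conjecture that it is projective is false.

**Contents.** 1. Introduction. 2. The completions and the extended Hodge line bundle. 3. Proof of the embedding theorem. 4. Sections on the base of a contraction. Appendix A. Bounded sheaves.

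## 1. Introduction

A period map equips a moduli space with a natural line bundle, built from the Hodge filtration, and one would like its sections to embed a compactification. In the classical case, where $D$ is Hermitian symmetric, Baily and Borel [BB] do this with automorphic forms on $\Gamma\backslash D$. In the non-classical case there is no such ambient supply of sections. They have to be constructed separately for each period map, and it is not clear in which degrees they appear. In this paper we bound those degrees.

### 1.1. An effective Baily–Borel type embedding

Let $\overline B$ be a smooth complex projective variety of dimension $d\ge1$, let $Z$ be a reduced simple normal crossing divisor, and put $B=\overline B\setminus Z$. Fix a polarized integral variation of Hodge structure on $B$ of rank $r$, effective of weight $n$, with unipotent local monodromy. Write $\Gamma$ for its monodromy group and $\Phi:B\to\Gamma\backslash D$ for its period map. The canonical extensions $\mathcal F^p_{\rm e}$ of the Hodge bundles define the extended augmented Hodge line bundle, or Griffiths bundle,
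$$\Lambda_{\rm e}=\bigotimes_{p=1}^n\det\mathcal F^p_{\rm e}.$$

Green, Griffiths, Laza and Robles [GGLR] extend $\Phi$ to a map of sets $\Phi^0:\overline B\to\overline\wp^0$. It records the weight filtration and the graded quotients of the limit mixed Hodge structure, modulo $\Gamma$. They denote by $\hat\wp^0$ the set of connected components of its fibres. Their main result [GGLR, Theorem 1.1.15] states that the Hodge line bundle is ample on $\hat\wp^0$, provided that $\hat\wp^0$ is an analytic space and $\Phi_*$ is generically injective.

Building on [BBT] and [GGR], Bakker, Filipazzi, Mauri and Tsimerman [BFMT] removed both hypotheses by proving that $\Lambda_{\rm e}$ is semiample. Thus
$$\hat\wp^0=\operatorname{Proj}\bigoplus_{m\ge0}H^0(\overline B,\Lambda_{\rm e}^m)$$
is a normal projective variety. Hu, Liu and Shen [HLS] have given a second proof.

These theorems do not bound the power needed. The effective results of Kollár [Ko], Siu [Siu] and Demailly [De] require smoothness or mild singularities, which $\hat\wp^0$ need not have. For instance, every normal variety finite over a compact Shimura variety of neat level occurs as a $\hat\wp^0$.

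A matrix is *neat* if its eigenvalues generate a torsion-free group. Fix $\mu\ge1$ such that $\gamma^\mu$ is neat for every $\gamma\in\Gamma$. We may take $\mu=1$ if $\Gamma$ is neat, and $\mu=|\mathrm{GL}_r(\mathbb F_3)|$ in all cases. Our main result is the following.

**Theorem 1.1.1.** *For each $d$ there is a constant $c$ with the following property. Suppose that $v=\operatorname{vol}(K_{\overline B}+Z)$ is positive, and set*
$$m_0=\bigl(2\mu r(1+v)\bigr)^{c}.$$
*Then $\Lambda_{\rm e}^\mu$ is the pullback of an ample line bundle $A$ on $\hat\wp^0$, and:*

1. *for every $m\ge m_0$, the bundle $A^m$ is very ample and has no higher cohomology;*
2. *the ring $\bigoplus_m H^0(\overline B,\Lambda_{\rm e}^{\mu m})$ is generated in degrees $m\le m_0$;*
3. *the degree of $\hat\wp^0$ with respect to $A$ is at most $m_0$.*

**Corollary 1.1.2.** *For fixed $d,r,v_0$, the varieties $\hat\wp^0$ with $0<v\le v_0$ form a bounded family.*

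**Remark 1.1.3** (*The hypothesis $v>0$*). It holds whenever $\Phi_*$ is generically injective [Zu]. In general it can be arranged by removing a divisor from $B$, which does not change $\hat\wp^0$.

**Remark 1.1.4** (*The line bundle*). In [GGLR] the product is taken only over $p\ge\lceil (n+1)/2\rceil$. For $n=1$ or $n$ even, $\Lambda_{\rm e}$ is a power of that bundle up to torsion. For odd $n\ge3$ the shorter product need not descend, by an example of Bakker recorded in [GGR]. We therefore follow [BFMT].

**Remark 1.1.5** (*Sharpness*). No bound in terms of $d$, $r$ and the Hodge volume $\Lambda_{\rm e}^d$ alone is possible. With these fixed, the least very ample power can grow linearly in $v$ (§3.1). So the dependence on $v$ is optimal up to the exponent. We do not determine the best exponent. Nor do we decide whether the Hodge volume can replace $v$ when $\Phi$ has degree one onto its image.

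The main conjecture of [GGLR], their Conjecture 1.1.6, asserts that $\overline\wp^0$ itself is projective and that $\Phi^0$ is a morphism. Our second result shows that one cannot pass from $\hat\wp^0$ to $\overline\wp^0$.

**Theorem 1.1.6.** *Let $B$ be a connected component of the space of smooth quintics in $\mathbb P^4$ with a level $\ell$ structure on $H^3$, where $\ell$ is a sufficiently large prime. There is a compactification $\overline B$ as above for which no Hausdorff topology on $\overline\wp^0$ makes $\Phi^0$ continuous. In particular, [GGLR, Conjecture 1.1.6] is false.*

This also contradicts the Hausdorff property asserted in [GGLR, §2.3] and [GGR]. We make no use of that assertion.

### 1.2. Ample line bundles on the base of a contraction

The main ingredient of Theorem 1.1.1 is purely algebraic. Let $b\ge2$. We say that a coherent sheaf $\mathcal G$ on $\mathbb P^N$ has *size at most $b$* if, for some integer $0\le a\le b$, it is $a$-regular in the sense of Castelnuovo–Mumford and $h^0(\mathcal G(a))\le b$. If a scheme $T$ comes with a finite morphism $\iota:T\to\mathbb P^N$, we put $\mathcal O_T(1)=\iota^*\mathcal O(1)$ and measure a sheaf on $T$ by its direct image.

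**Theorem 1.2.1.** *For each $N$ there is a constant $c$ with the following property. Let $T$ be finite over $\mathbb P^N$. Let $\pi:T\to S$ be a morphism to a projective scheme with $\pi_*\mathcal O_T=\mathcal O_S$, and let $A$ be an ample line bundle on $S$. Suppose that $\mathcal O_T$ and $L=\pi^*A$ have size at most $b$.*

*Then $A^m$ is very ample and has no higher cohomology for all $m\ge b^c$. Moreover, the section ring of $A$ is generated in degrees at most $b^c$, and $\deg_AS\le b^c$.*

The scheme $T$ may be reducible and non-reduced, and no bound on $S$ or $\pi$ is assumed.

**Convention.** Once $b$ is given, a number or a sheaf is called *bounded* if its absolute value or size is at most $b^c$, with $c$ depending only on $N$. A scheme is bounded if its structure sheaf is. The exponent may increase at each step. This is harmless because the number of *successive* steps in every argument depends only on $N$, even when many objects are treated in parallel. The operations that preserve boundedness are collected in Appendix A.

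## 2. The completions and the extended Hodge line bundle

### 2.1. Review

Let $Z_I^*$ denote the open strata of $(\overline B,Z)$. Along $Z_I^*$ the monodromy logarithms $N_i$, $i\in I$, define a weight filtration $W^I$. Its graded quotients form a polarizable integral variation, with period map $\Phi^0_I$. We use the following results.

**(a)** Canonical extensions commute with pullback by morphisms of normal crossing pairs. The extended Hodge filtration induces the canonical extension of the graded variation over the closure of $Z_I^*$. For $I\subset J$ and $m_j>0$, the filtration $W^J$ is the weight filtration of $\sum_{j\in J\setminus I}m_jN_j$ relative to $W^I$ [CK, CKS].

**(b)** Let $C\subset\overline B$ be an irreducible curve with generic point in $Z_I^*$. Then $\Lambda_{\rm e}\cdot C\ge0$, with equality exactly when $\Phi_I^0$ is constant on $C\cap Z_I^*$ [GGLR, §1.2].

**(c)** The bundle $\Lambda_{\rm e}$ is semiample [BFMT].

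**(d)** A period map on $\mathbb C^*$ is constant. A polarized variation on a manifold extends across analytic subsets of codimension at least two [GS].

Let $\pi:\overline B\to X$ be the contraction defined by (c). The proof of Lemma 2.2.1 shows that $\Phi^0$ is constant on the fibres of $\pi$. Together with (b), this identifies $X$ with $\hat\wp^0$.

### 2.2. Descent

That some power of $\Lambda_{\rm e}$ descends is due to Green, Griffiths and Robles [GGR]. We need to know which power, so we give a version of their argument, shortened by (c).

**Lemma 2.2.1.** *We have $\Lambda_{\rm e}^\mu=\pi^*A$ for an ample line bundle $A$ on $X$.*

*Proof.* It suffices to trivialize $\Lambda_{\rm e}^\mu$ near each fibre $F$ of $\pi$. By (c), some $\Lambda_{\rm e}^k$ has a nowhere vanishing section $\sigma$ near $F$. The $k$-th roots of $\sigma$ have a monodromy character $\chi$ on $\pi_1(F)$, with values in the roots of unity. We must show that $\chi^\mu=1$. Any two points of a connected finite cover of $F$ lie on a connected curve. So it is enough to check this on each connected, possibly reducible, curve $C\subset F$.

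By (b), the graded variation at the generic point of a component of $C$ has constant period map, and hence finite monodromy. Its local monodromies are unipotent, so they are trivial. By (a), the weight filtration therefore does not change at the special points of the component. Thus the $\mathrm{Gr}^W_j$ form integral local systems on all of $C$, with flat Hodge filtrations, and
$$\Lambda_{\rm e}|_C=\bigotimes_{p,j}\det F^p\mathrm{Gr}_j^W$$
is flat. Pushing a loop of $C$ into $B$ gives an element $\gamma\in\Gamma$ that preserves $W$. The monodromy of $\Lambda_{\rm e}|_C$ along the loop is $\prod_{p,j}\det(\gamma\,|\,F^p\mathrm{Gr}^W_j)$.

This number has absolute value one, because $\mathrm{Gr}^W_j=F^p\oplus\overline{F^{j+1-p}}$ and $\gamma$ has determinant $\pm1$ on $\mathrm{Gr}^W_j$. By the maximum principle $\sigma|_C$ is flat, so the number is the value of $\chi$ on the loop. Its $\mu$-th power is both a root of unity and a product of eigenvalues of $\gamma^\mu$. Hence it equals $1$. ∎

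### 2.3. Degrees on curves

We need a crude Arakelov inequality. The slope argument is Nitsure's [Ni].

**Lemma 2.3.1.** *If $\overline B$ is a curve of genus $g$ and $\kappa=\max(0,2g-2+|Z|)$, then $\deg\Lambda_{\rm e}\le r^3\kappa$.*

*Proof.* The logarithmic Higgs bundle $E=\bigoplus E^p$, with $E^p=\mathcal F_{\rm e}^p/\mathcal F_{\rm e}^{p+1}$, is semistable of degree zero [Si]. Consecutive Harder–Narasimhan slopes of the vector bundle $E$ differ by at most $\kappa$, since a larger gap would give a Higgs subbundle of positive degree. So every subbundle of $E$ has degree at most $r^2\kappa$, and $\deg\mathcal F^p_{\rm e}\le r^2\kappa$. If $E^p=0$, then $\bigoplus_{q\ge p}E^q$ is a Higgs subbundle, and $\deg\mathcal F_{\rm e}^p\le0$. At most $r$ indices $p$ remain. ∎

### 2.4. Proof of Theorem 1.1.6

We find two sequences on one boundary divisor that have the same graded periods, but whose limits have inequivalent weight filtrations.

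Let $B_0\subset\mathbb P^{125}$ be the space of smooth quintics, and let $V=H^3$ with its intersection form $\langle\,,\rangle$. Take a log resolution $\overline B_0\to\mathbb P^{125}$ of the irreducible discriminant, with strict transform $Z_0$. Choose $b_0\in Z_0$ over the quintic $X_0=\{x_0\cdots x_4=0\}$.

Let $\Pi$ be the monodromy group of a punctured tubular neighbourhood of the one-nodal locus, with base point near $b_0$. Let $\delta$ be the vanishing cycle. The weight filtration along this locus is $\mathbb Q\delta\subset\delta^\perp\subset V_{\mathbb Q}$. Let $W'$ be the weight filtration at $b_0$.

*Step 1: the line $W'_0$.* The variety $X_0$ has normal crossings, and its dual complex is $S^3$. For a degeneration with Du Bois central fibre, specialization is an isomorphism on the pieces $I^{p,q}$ with $pq=0$ (Steenbrink; see [KLSV, §1]). So $W_0'$ is a line. Let $w$ be a primitive integral generator.

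The operator $N=\langle\cdot,\delta\rangle\delta$ is a morphism of type $(-1,-1)$ of the limit mixed Hodge structure at $b_0$. Thus $Nw=0$, that is, $w\in\delta^\perp$. If $\delta$ lay in $W_0'$, then $N$ would kill $(W_0')^\perp=W'_5$. Strictness would give $\operatorname{im}N=N(W_2')=0$, which is false. So $w$ is nonzero in $\delta^\perp/\mathbb Q\delta$.

*Step 2: an element of $\Pi$ that moves $W_0'$.* The family of quintics is versal at a quintic whose only singularity has type $A_3$. Near such a point the braid group on four strands acts through transvections $T_\delta,T_{\delta'},T_{\delta''}$, where
$$\langle\delta,\delta'\rangle=\pm1,\qquad \langle\delta',\delta''\rangle=\pm1,\qquad\langle\delta,\delta''\rangle=0.$$
Braids in which the first two strands stay very close give elements of $\Pi$. So $\Pi$ contains $T_{\delta''}$ and the full twist $\tau=(T_\delta T_{\delta'})^3$. The latter is $-1$ on the span of $\delta,\delta'$ and $+1$ on its orthogonal complement, so $\tau\delta''=\delta''\pm2\delta$. Hence $\Pi$ contains
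$$u=\tau T_{\delta''}\tau^{-1}T_{\delta''}^{-1}=T_{\delta''\pm2\delta}\,T_{\delta''}^{-1}.$$
This element acts trivially on the graded quotients of $\mathbb Q\delta\subset\delta^\perp\subset V_{\mathbb Q}$, and $uw=w\pm2\langle w,\delta''\rangle\delta$.

The space $\delta^\perp/\mathbb Q\delta$ is $H^3$ of a smooth member of the very ample system $|5H-2E|$ on the blow-up of $\mathbb P^4$ at the node. The class of $\delta''$ is a vanishing cycle for this system. By Lefschetz theory its $\Pi$-orbit spans $\delta^\perp/\mathbb Q\delta$. After conjugating $u$ in $\Pi$, we therefore have $uw=w+k\delta$ with $k\ne0$.

*Step 3: level structure.* Let $\ell\ge3$ be a prime dividing neither $k\delta$ nor $2w\pm k\delta$. The monodromy group $\Gamma$ of the level cover $B\to B_0$ is trivial modulo $\ell$. It is thus neat, and the local monodromies are unipotent. Since $u^{\pm1}w\not\equiv\pm w\pmod\ell$, the filtrations $u^{\pm1}W'$ are not $\Gamma$-conjugate to $W'$.

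Choose $\overline B\to\overline B_0$ equivariant under deck transformations, and let $g$ be the deck transformation defined by $u$. Let $Z_1$ be the divisor over $Z_0$ singled out by a lift of the base point. In the corresponding local sheet choose general points $x_i\in Z_1^*$ converging to a point $b$ over $b_0$.

Because $u\in\Pi$, we have $gZ_1=Z_1$. Because $u$ acts trivially on the graded quotients, $x_i$ and $gx_i$ have the same image under the period map of $Z_1^*$. But the weight filtrations at $b$ and $gb$ are $W'$ and $u^{\pm1}W'$. So $\Phi^0(x_i)=\Phi^0(gx_i)$ for all $i$, while $\Phi^0(b)\ne\Phi^0(gb)$. ∎

## 3. Proof of the embedding theorem

In this section we deduce Theorem 1.1.1 from Theorem 1.2.1, which is proved in §4. We begin with the lower bound.

### 3.1. An example with $B$ a curve

The modular curve $X(3)\cong\mathbb P^1$ has four cusps and neat monodromy, and its Hodge bundle has degree one. Let $\overline B\to X(3)$ be a double cover of genus $g\ge2$, unramified over the cusps, and pull back the universal elliptic curve. Then $\hat\wp^0=\overline B$, $r=2$, $\deg\Lambda_{\rm e}=2$ and $v=2g+6$.

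Here $\Lambda_{\rm e}$ is the hyperelliptic line bundle, so $\Lambda_{\rm e}^m$ is very ample only for $m\ge g+1=v/2-2$. Taking the product with $X(3)^{d-1}$ gives linear growth in every dimension. This proves the claim in Remark 1.1.5.

### 3.2. Proof of Theorem 1.1.1

Take $N=d$ and $b=2\mu r(1+v)$. By Lemma 2.2.1 and Theorem 1.2.1, it suffices to find a bounded normal variety $Y$, birational to $B$, such that $Y\dashrightarrow X$ is a morphism and the pullback of $A$ is bounded. General resolution of singularities does not provide polynomial bounds. We use instead a finite quotient of a toroidal variety, constructed as in Bogomolov–Pantev [BP] and Abramovich–de Jong [AdJ].

#### Step 1: a projection of bounded degree

Write $K=K_{\overline B}$. By [HMX2, Theorem 1.3], the system $|k(K+Z)|$ is birational for some $k=k(d)$. Blow up, adding the exceptional divisors to $Z$. This changes neither $v$ nor $X$. We may then assume that the moving part $M$ of the system is free. Clearly $M^d\le k^dv$.

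By [HMX1, Lemma 3.2], for a free birational $M$ and a reduced $Z$ one has
$$Z\cdot\bigl((4d+2)M\bigr)^{d-1}\le2^d\operatorname{vol}\bigl(K+Z+(4d+2)M\bigr).$$
So $Z\cdot M^{d-1}$ is bounded. The curve cut out by $d-1$ general members of $|M|$ is birational to a projective curve of degree $M^d$, so its genus is bounded. By adjunction and Lemma 2.3.1,
$$M^d,\quad K\cdot M^{d-1},\quad Z\cdot M^{d-1},\quad \mu\Lambda_{\rm e}\cdot M^{d-1}\quad\text{are bounded.}\tag{3.2.1}$$

Choose $d+1$ general sections of $M$. They define a generically finite morphism $\varphi:\overline B\to\mathbb P^d$ with ramification divisor $R\sim K+(d+1)M$. The support $\Delta$ of $\varphi_*(Z+R)$ has bounded degree.

Let $B'$ be the normalization of $\mathbb P^d\setminus\Delta$ in $\mathbb C(B)$. By purity it is étale over $\mathbb P^d\setminus\Delta$. Outside a subset of codimension at least two it is an open subset of $B$, so by (d) it carries the variation.

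#### Step 2: a toroidal cover

We choose affine coordinates $z_1,\dots,z_d$ and polynomials $F_j\in\mathbb C[z_1,\dots,z_j]$ by descending induction. Let $D_d$ be an equation of $\Delta$. Given $D_j$, change $z_1,\dots,z_j$ linearly so that its degree in $z_j$ equals its total degree. Let $F_j$ be the monic square-free part of $z_j(z_j-1)D_j$, and let $D_{j-1}$ be the discriminant of $F_j$ with respect to $z_j$. The degrees $\delta_j$ of the $F_j$ are bounded.

Put $U_j=\{F_1\cdots F_j\ne0\}\subset\mathbb A^j$. The roots $a_{j1},\dots,a_{j\delta_j}$ of $F_j$ are distinct and unramified over $U_{j-1}$. Let $\hat U_j\to U_j$ be the connected étale cover obtained by adjoining the roots of $F_1,\dots,F_j$.

Let $\mathcal U_j$ be the list of cross-ratios of all ordered quadruples of distinct elements of
$$\{\infty,z_i,a_{i1},\dots,a_{i\delta_i}\},\qquad i\le j.$$
These are units on $\hat U_j$, and they include $z_1,\dots,z_j$. Let $\hat Y_j$ be the normalization in $\mathbb C(\hat U_j)$ of the closure of the image of $\hat U_j\to(\mathbb P^1)^{\mathcal U_j}$.

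We claim that $\hat U_j\subset\hat Y_j$ is toroidal. Three standard operations preserve toroidal embeddings [KKMS, AdJ]:

- normalizing in a finite étale cover of the open part;
- taking the normalized closure of the graph of a unit of the open part;
- passing to a stable pointed curve that is smooth over the open part, with the marked sections added to the boundary.

Assume the claim for $j-1$. Use the first operation to adjoin the $a_{j\alpha}$. Use the second to make all cross-ratios of $\infty,a_{j1},\dots,a_{j\delta_j}$ into morphisms to $\mathbb P^1$. The cross-ratios embed $\overline M_{0,k}$ in a product of projective lines [GHP], so we now have a morphism to $\overline M_{0,\delta_j+1}$. Pull back the universal curve $\overline M_{0,\delta_j+2}$. The result is a toroidal compactification of $\hat U_j$ that is finite over $(\mathbb P^1)^{\mathcal U_j}$. So it is $\hat Y_j$, and the claim follows.

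Let $\hat U\to U_d$ be a finite Galois étale cover dominating both $\hat U_d$ and $B'|_{U_d}$. The normalization $\hat Y$ of $\hat Y_d$ in $\hat U$ is toroidal. The Galois group permutes $\mathcal U_d$, so it acts on $\hat Y$. Set
$$Y=\hat Y/\operatorname{Gal}\bigl(\mathbb C(\hat U)/\mathbb C(B)\bigr).$$

#### Step 3: $Y$ maps to $X$

Take a projective toroidal resolution $\tilde Y\to\hat Y$ with simple normal crossing boundary [KKMS, Nz]. Choose a normal crossing modification of $\tilde Y$ that maps to $\overline B$. Comparing on it, we see that the local monodromies on $\tilde Y$ are unipotent. By (a), we also see that sections generating a power of $\Lambda_{\rm e}$ on $\overline B$ give generating sections on $\tilde Y$. So $\tilde Y\to X$ is a morphism.

Each fibre of $\tilde Y\to\hat Y$ is a connected finite union of algebraic tori, each lying in an open stratum. By (b) and (d), the map to $X$ is constant on every translate of a one-parameter subgroup of such a torus. Hence it is constant on the fibre. It therefore factors through the normal variety $\hat Y$, and then through $Y$.

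Write $\pi:Y\to X$ for this morphism, and put $L=\pi^*A$. Since $Y$ is normal and birational to $\overline B$, we have $\pi_*\mathcal O_Y=\mathcal O_X$.

#### Step 4: $Y$ and $L$ are bounded

The number $t=|\mathcal U_d|\le\sum(\delta_j+2)^4$ is bounded. The cross-ratios define a finite morphism $Y\to\operatorname{Sym}^t\mathbb P^1=\mathbb P^t$.

Write each cross-ratio in the usual way as $u'/u''$, where $u'$ and $u''$ are products of at most two differences. The morphism is given by the coefficients of the binary form $\prod(u'T_0-u''T_1)$. These coefficients are Galois invariant and integral over $\mathbb C[z]$. They grow at most like $(1+|z|)^{2t}$, since the roots grow at most linearly. So they are polynomials of degree at most $2t$.

Compose with a general projection to obtain a finite morphism $\iota:Y\to\mathbb P^d$, and put $H=\iota^*\mathcal O(1)$. On a common resolution of $Y$ and $\overline B$, the divisor $2tM-H$ is then effective.

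Let $\omega_Y$ be the direct image of the canonical bundle of a resolution. For $j=0,1$, the sheaf $\omega_Y\otimes L^j$ is $(d+1)$-regular by Kawamata–Viehweg vanishing, and
$$h^0\bigl(\omega_Y\otimes L^j(d+1)\bigr)\le h^0(\overline B,G_j),\qquad G_j=K+j\mu\Lambda_{\rm e}+2t(d+1)M.$$
Fix a point $x$ in a general fibre of $\varphi$. Intersecting with the preimage of a general line through $\varphi(x)$ shows that a nonzero section of $G_j$ vanishes at $x$ to order at most $G_j\cdot M^{d-1}$. By (3.2.1), $h^0(G_j)$ is therefore bounded. So $\omega_Y\otimes L^j$ is bounded.

Since $Y$ is normal, duality for $\iota$ gives
$$\iota_*L^{-j}=\mathcal Hom\bigl(\iota_*(\omega_Y\otimes L^j),\omega_{\mathbb P^d}\bigr).$$
By Lemma A.1, the sheaves $\mathcal O_Y$ and $L^{-1}$ are bounded, and hence so is $L$. ∎

## 4. Sections on the base of a contraction

### 4.1. Formulation of the result

We keep the notation of Theorem 1.2.1 and put $e=\dim S$. The main point is the following.

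**Proposition 4.1.1.** *The bundle $L^m$ is globally generated for some bounded $m\ge1$.*

If $e=0$ then $L$ is trivial, so assume $e\ge1$. Let $P_1,\dots,P_t$ be the $e$-dimensional components of $S_{\rm red}$, with generic points $\eta_i$. A subscheme or sheaf on $T$ is *negligible* if the image of its support in $S$ has dimension less than $e$.

For a coherent sheaf $\mathcal E$ on $S$ put
$$\lambda(\mathcal E)=\lim_{m\to\infty}\frac{h^0(\mathcal E\otimes A^m)}{m^e}=\frac1{e!}\sum_i\operatorname{length}_{\eta_i}(\mathcal E)\,(A^e\cdot P_i).$$
This function is additive in exact sequences. The symbol $O(m^{e-1})$ always denotes an estimate valid for all $m\ge1$ with a *bounded* constant.

**Outline of the proof.** As in [BBT] and [HLS], we lift sections from a thickened divisor and use induction on dimension. Serre vanishing on $S$ would give no bound, so we replace it by two estimates. The first is a Riemann–Roch inequality in the spirit of Kollár–Matsusaka [KM], which produces the divisor. The second gives a section of bounded degree that kills the obstructions to lifting for all powers of $L$ at once.

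### 4.2. Step 1: a Riemann–Roch inequality

Let $\mathcal G$ be bounded, and let $a$ be as in Corollary A.4(ii). For $m\ge0$, the number $h^0(\mathcal G(a)\otimes L^m)$ is a polynomial in $m$ with bounded coefficients. It also equals $h^0(\pi_*(\mathcal G(a))\otimes A^m)$. Therefore
$$h^0(\mathcal G(a)\otimes L^m)=\lambda\bigl(\pi_*(\mathcal G(a))\bigr)m^e+O(m^{e-1}),\tag{4.2.1}$$
and the leading coefficient is bounded. A general section of $\mathcal O(a)$ embeds $\mathcal G$ in $\mathcal G(a)$. So $\lambda(\pi_*\mathcal G)$ is bounded, and in particular so is $\deg_AS$. If $\mathcal G$ is negligible, then $h^0(\mathcal G\otimes L^m)=O(m^{e-1})$.

Call an $e$-dimensional subvariety of $T$ a *multisection* if it maps onto some $P_i$.

**Lemma 4.2.2.** *Let $Q$ be a multisection of bounded degree, and let $j$ be a bounded integer. Then $H^0(Q,L^k(j))\ne0$ for all $k$ above a bounded threshold.*

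*Proof.* Embed $\mathcal O_Q(j)$ in $\mathcal O_Q(a)$, with $a$ bounded and large enough for (4.2.1). The cokernel is bounded and negligible. Hence $h^0(Q,L^k(j))\ge k^e/e!-O(k^{e-1})$. ∎

**Proposition 4.2.3.** *Let $\mathcal G$ be a bounded sheaf on $T$.*

*(i) Every coherent subsheaf $\mathcal E\subset\pi_*\mathcal G$ satisfies $h^0(\mathcal E\otimes A^m)\le\lambda(\mathcal E)m^e+O(m^{e-1})$, with a constant independent of $\mathcal E$.*

*(ii) We have $h^0(\mathcal G\otimes L^m)=\lambda(\pi_*\mathcal G)m^e+O(m^{e-1})$.*

*Proof.* (i) Intersect $\mathcal E$ with the direct image of the filtration in Lemma A.3. By additivity of $\lambda$, we may assume $\mathcal E\subset\pi_*\omega_Q$, where $Q$ is a subvariety of bounded degree. If $Q$ is negligible we are done. Otherwise $P=\pi(Q)$ is one of the $P_i$. Put $\kappa=\dim Q-e$, and choose resolutions $\tilde Q\to\tilde P$.

Let $\tilde Q'\subset\tilde Q$ be cut out by $\kappa$ general hyperplanes. It resolves a multisection $Q'$ with $\deg Q'=\deg Q$. The degree $\rho$ of $Q'\to P$ is bounded, because $\lambda(\pi_*\mathcal O_{Q'})$ is. The sections of a bounded power of $\mathcal O_T(1)$ separate any $\rho$ points. Multiplying them by a section from Lemma 4.2.2, we find a bounded $k$, independent of $Q'$, such that $H^0(Q',L^k(\kappa))$ spans the generic stalk of $\pi_*(L^k(\kappa)|_{Q'})$.

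Each $s\in H^0(Q',L^k(\kappa))$ gives a map
$$\pi_*\omega_Q\longrightarrow\pi_*\bigl(\omega_{Q'}(-\kappa)\bigr)\xrightarrow{\ s\ }\pi_*\omega_{Q'}\otimes A^k\xrightarrow{\ \mathrm{Tr}\ }\omega_P\otimes A^k,$$
where the first arrow is restriction and adjunction. The trace pairing is nondegenerate, and the $Q'$ sweep out a dense subset of $Q$. So, as $Q'$ and $s$ vary, these maps are jointly injective at the generic point of $P$.

The sheaf $\mathcal E$ is torsion-free on $P$, of some bounded rank $\rho'$. A suitable choice of $\rho'$ of the maps gives an injection
$$\mathcal E\hookrightarrow(\omega_P\otimes A^k)^{\oplus\rho'}.$$
By Kawamata–Viehweg vanishing, $h^0(\omega_P\otimes A^m)$ is a polynomial for $m\ge1$, with leading term $(A^e\cdot P)m^e/e!$. Its values at $m=1,\dots,e+1$ are at most $h^0(\omega_{Q'}\otimes L^m)$, so its coefficients are bounded. This proves (i).

(ii) The upper bound is a case of (i). For the lower bound, let $\mathcal C$ be the cokernel of an injection $\mathcal G\to\mathcal G(a)$, with $a$ as in (4.2.1). Let $\mathcal E$ be the image of $\pi_*(\mathcal G(a))\to\pi_*\mathcal C$. Then
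$$h^0(\mathcal G\otimes L^m)\ge h^0(\mathcal G(a)\otimes L^m)-h^0(\mathcal E\otimes A^m).$$
Apply (4.2.1) to the first term and (i) to the second. ∎

### 4.3. Step 2: sections of bounded degree

The components of $T$ are bounded in number and degree. Cutting them by general hyperplanes gives multisections $Q_i\to P_i$ of bounded degree. Let $V_m$ be the image of $H^0(T,L^m)\to H^0(Q_i,L^m)$. Proposition 4.2.3(ii), applied to $\mathcal O_T$ and to the ideal of $Q_i$, gives
$$\dim V_m=(A^e\cdot P_i)\,m^e/e!+O(m^{e-1}).$$
Suppose that the rational map defined by $V_m$ is not generically finite. Then a general hyperplane section of $Q_i$ dominates its image, so restriction to that section is injective on $V_m$. The hyperplane section is negligible, so $\dim V_m=O(m^{e-1})$. This is impossible once $m$ passes a bounded threshold.

For the proof of Proposition 4.1.1 we may replace $A$ by a bounded power. We can therefore choose $s_0,\dots,s_e\in H^0(T,L)=H^0(S,A)$ such that the $s_j/s_0$ form a transcendence basis of every $\mathbb C(P_i)$.

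By a *form* we mean a nonzero homogeneous polynomial in $s_0,\dots,s_e$. It is *bounded* if its degree is. A form is nonzero at every $\eta_i$, so its zero scheme is negligible.

**Lemma 4.3.1.** *(i) Let $\phi:\mathcal G\to\mathcal G'$ be a map of bounded sheaves on $T$. Suppose that $\sigma\in H^0(\mathcal G')$ lies in the image of $\pi_*\phi$ at every $\eta_i$. Then $f\sigma$ lifts to $H^0(\mathcal G\otimes L^{\deg f})$ for some bounded form $f$.*

*(ii) For every bounded $\mathcal G$, some bounded form kills all negligible subsheaves of $\mathcal G$.*

*Proof.* (i) Let $\mathcal K=\ker\phi$, and let $\mathcal H$ be the kernel of $(\phi,-\sigma):\mathcal G\oplus\mathcal O_T\to\mathcal G'$. The sequence $0\to\pi_*\mathcal K\to\pi_*\mathcal H\to\mathcal O_S$ is exact, and its last map is surjective at the $\eta_i$. By Proposition 4.2.3(ii), the image of $H^0(\mathcal H\otimes L^k)$ in $H^0(L^k)$ has codimension $O(k^{e-1})$. The forms of degree $k$ span a space of dimension at least $k^e/e!$. So for some bounded $k$ one of them lies in the image.

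(ii) Take the filtration of Lemma A.3, of length $l$. Apply (i) to $0\to\bigoplus\mathcal O_Q$ with $\sigma=1$, the sum being over the negligible $Q$ in the filtration. This gives a bounded form $f$ vanishing on those $Q$. A negligible subsheaf contributes nothing to the other graded pieces, so $f^l$ kills it. ∎

### 4.4. Step 3: a uniform bound on torsion

**Proposition 4.4.1.** *For every bounded $\mathcal G$ there is a bounded form $f$ with the following property. For all $m\ge0$, any class in $H^1(T,\mathcal G\otimes L^m)$ that is killed by some form is killed by $f$.*

*Proof.* We transfer the question to $Q=\bigsqcup Q_i$, on which $L$ is big, by means of a bounded correspondence.

*The correspondence.* Let $p,q$ be the projections of $T\times Q$. Let $\mathcal R_0\subset T\times Q$ be the bounded subscheme defined by the equations $p^*s_j\,q^*s_k=p^*s_k\,q^*s_j$. Put $\xi=p^*s_0$ and $\xi'=q^*s_0$. Every form $h$ of degree $k$ satisfies
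$$\xi^k\,q^*h=\xi'^{\,k}\,p^*h\quad\text{on }\mathcal R_0.\tag{4.4.2}$$

The Artin local ring $O_i=\mathcal O_{S,\eta_i}$ is finite over the field $K_0=\mathbb C(s_1/s_0,\dots,s_e/s_0)$. Put $T_i=T\times_S\operatorname{Spec}O_i$. The locus $\xi'\ne0$ in $\mathcal R_0\times_TT_i$ is $\bigsqcup_jT_i\otimes_{K_0}\mathbb C(Q_j)$. It is finite over $T_i$, so it is closed as well as open.

Let $O_i'$ be the local factor of $O_i\otimes_{K_0}\mathbb C(Q_i)$ through which the natural map to $\mathbb C(Q_i)$ factors. It is a nonzero finite free $O_i$-algebra. The scheme $\mathcal R_i=T_i\otimes_{O_i}O_i'$ is open and closed in $\mathcal R_0\times_TT_i$.

Let $\Sigma$ be the reduced closure of $\bigcup_{i\ge1}\mathcal R_i$. It is a union of irreducible components of $\mathcal R_0$, so it is bounded. By the choice of $O_i'$, the two maps $\pi p$ and $\pi q$ agree on $\Sigma$. Choose a bounded $\nu\ge1$ such that the $\nu$-th power of the nilradical of $\mathcal R_0$ is zero. Let $\mathcal R\subset\mathcal R_0$ be defined by $I_\Sigma^\nu$. Then $\mathcal R$ is bounded, and $\mathcal R\times_TT_i=\mathcal R_i$. From now on $p$ and $q$ denote the projections of $\mathcal R$.

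*Pulling back by $p$.* Since $O_i\to O_i'$ splits as a map of modules, $\mathcal G\to p_*p^*\mathcal G$ has a retraction over each $T_i$. Apply Lemma 4.3.1(i) to
$$\mathcal Hom(p_*p^*\mathcal G,\mathcal G)\to\mathcal Hom(\mathcal G,\mathcal G),\qquad\sigma=\mathrm{id}.$$
We obtain a bounded form $f_1$ such that multiplication by $f_1$ on $\mathcal G$ factors through $p_*p^*\mathcal G$. By the Leray sequence, for every $m$,
$$f_1\text{ kills the kernel of }H^1(T,\mathcal G\otimes L^m)\to H^1\bigl(\mathcal R,p^*(\mathcal G\otimes L^m)\bigr).\tag{4.4.3}$$

*Comparing $p^*L$ with $q^*L$.* The two bundles are identified on $\Sigma$, where $\xi=\xi'$. In local frames that agree on $\Sigma$ we have $\xi'=\xi+\zeta$ with $\zeta\in I_\Sigma$. For $m\in\mathbb Z$ put
$$u_m=\sum_{j<\nu}\binom mj\zeta^j\xi^{\nu-j},$$
which is formally $\xi^\nu(\xi'/\xi)^m$. Replacing $\xi'$ by $(1+\tau)\xi'$ with $\tau\in I_\Sigma$ multiplies $u_m$ by $(1+\tau)^m$. Also, for $k\ge0$,
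$$u_m\,u_{-m-k}\,\xi'^{\,k}=\xi^{2\nu+k}.\tag{4.4.4}$$
Both identities can be checked in $\mathbb Q[\xi,\zeta,\tau]/(\zeta,\tau)^\nu$, where $\xi$ is not a zero divisor and may be inverted. The first shows that $u_m$ is a global section of $p^*L^{\nu-m}\otimes q^*L^m$. The essential point is that $\nu$ does not depend on $m$.

*Pushing forward by $q$.* The sheaf $\mathcal H=p^*(\mathcal G\otimes L^\nu)$ is bounded, and so are $q_*\mathcal H$ and $R^1q_*\mathcal H$. We regard sheaves on $Q$ as sheaves on $T$ through the finite map $Q\to T$. By Lemma 4.3.1(ii), a bounded form $f_2$ kills the torsion subsheaf of $R^1q_*\mathcal H$.

Choose a bounded $a\ge0$ with $H^1(Q,(q_*\mathcal H)(a)\otimes L^m)=0$ for all $m\ge0$. Choose sections $y$ of $\mathcal O_Q(a)$ and $y'$ of $L^j(-a)|_Q$, nonzero on every $Q_i$, with $j$ bounded (Lemma 4.2.2). By Lemma 4.3.1(ii), a bounded form $f_3$ kills the structure sheaf of the divisor of $yy'$. Then $f_3|_Q$ is divisible by $y$. Multiplying first by $y$, we see that $f_3$ kills $H^1(Q,q_*\mathcal H\otimes L^m)$ for all $m\ge0$.

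*Conclusion.* Let $\alpha\in H^1(T,\mathcal G\otimes L^m)$ be killed by a form $g$. The class $\beta=u_m\,p^*\alpha$ lies in the middle term of the exact sequence
$$0\to H^1(Q,q_*\mathcal H\otimes L^m)\to H^1(\mathcal R,\mathcal H\otimes q^*L^m)\to H^0(Q,R^1q_*\mathcal H\otimes L^m).$$
It is killed by $p^*g$. This section is invertible on $q^{-1}\{g\ne0\}$, because $\pi p=\pi q$ on $\Sigma$. So the image of $\beta$ on the right is a torsion section, and $q^*(f_2f_3)\,\beta=0$.

Let $k=\deg f_2f_3$. By (4.4.2) we get $\xi'^{\,k}p^*(f_2f_3)\,\beta=0$. Multiplying by $u_{-m-k}$ and using (4.4.4) gives
$$p^*\bigl(s_0^{2\nu+k}f_2f_3\,\alpha\bigr)=0.$$
By (4.4.3), the form $f=s_0^{2\nu+k}f_1f_2f_3$ kills $\alpha$. It is bounded and independent of $m$ and $\alpha$. ∎

### 4.5. Step 4: proof of Proposition 4.1.1

We use induction on $e\le N$. Let $f_0$ be a bounded form killing all negligible subsheaves of $\mathcal O_T$. Its kernel is the largest such subsheaf. So the bounded sheaf $\mathcal G=\mathcal O_T/\ker f_0$ has no nonzero negligible subsheaf, and every form acts injectively on it. For each form $g$ we obtain an exact sequence
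$$0\to\mathcal G\otimes L^{m-\deg f_0g}\xrightarrow{\ f_0g\ }L^m\to L^m|_{V(f_0g)}\to0.\tag{4.5.1}$$

Take $f$ of positive degree as in Proposition 4.4.1. Put $T'=V(f_0f^2)$ and $T''=V(f_0f)$. The scheme $T'$ is bounded and negligible. Apply the induction hypothesis to the Stein factorization of $T'\to S$. It gives a bounded $m$ such that $L^m|_{T'}$ is globally generated. We may take $m$ to be a positive multiple of $2\deg f_0f$.

Let $\sigma\in H^0(T',L^m)$. Let $\alpha$ be its image under the connecting map of (4.5.1) with $g=f^2$. The class $\alpha$ maps to zero in $H^1(L^m)$, and hence in $H^1(\mathcal G\otimes L^m)$. That is, $f_0f^2\alpha=0$. Proposition 4.4.1 then gives $f\alpha=0$.

But $f\alpha$ is the image of $\sigma|_{T''}$ under the connecting map for $g=f$. So $\sigma|_{T''}$ extends to $T$. It follows that $L^m$ has no base point on $T''$. A power of $f_0f$ shows that it has none elsewhere. ∎

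### 4.6. Step 5: proof of Theorem 1.2.1

The degree of $S$ was bounded in §4.2; when $e=0$ it is $h^0(\mathcal O_T)$. By Proposition 4.1.1, $A^k$ is globally generated for some bounded $k\ge1$. General sections define a finite morphism $h:S\to\mathbb P^N$ with $h^*\mathcal O(1)=A^k$.

The graph of $h\pi$ in $T\times\mathbb P^N$ is cut out by at most $(N+1)^2$ sections of $L^k\boxtimes\mathcal O(1)$, so it is bounded. By Lemma A.1, the sheaves $h_*A^j=(h\pi)_*L^j$ with $0\le j<k$ are all $a$-regular for one bounded $a$.

Consequently, for all $m\ge ak$:

- $A^m$ has no higher cohomology;
- $h_*A^m$ is globally generated, so $A^{m+k}$ is very ample;
- $H^0(A^m)\otimes H^0(A^k)\to H^0(A^{m+k})$ is surjective, so the section ring is generated in degrees at most $(a+1)k$. ∎

## Appendix A. Bounded sheaves

The arguments here are those of Mumford [Mu, Lecture 14] and Fujita [Fu], with the bounds recorded. Throughout, $T$ is a bounded scheme.

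A bounded sheaf on $T$ is a quotient of $\mathcal O_T(-a)^{\oplus k}$ with $a,k$ bounded. Bounded twists of bounded sheaves are bounded, as are direct sums of a bounded number of them. If $\iota_*\mathcal O_T$ is $a$-regular, then $\mathcal O_T(a+1)$ is very ample.

**Lemma A.1.** *Kernels, images and cokernels of maps between bounded sheaves are bounded. So are tensor products and $\mathcal Hom$ sheaves of two bounded sheaves. Products of two bounded schemes, and exterior products of bounded sheaves on them, are bounded via the Segre embedding. Higher direct images of bounded sheaves under the two projections are bounded.*

*Proof.* Let $\mathcal K$ be the kernel of $\mathcal F\to\mathcal G$ on $\mathbb P^N$. Its restriction to a general hyperplane is the kernel of the restricted map. By induction on $N$, that restriction is $a$-regular for a bounded $a$. Enlarge $a$ so that $\mathcal F$ is $a$-regular too.

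Mumford's argument shows that $H^i(\mathcal K(j))=0$ for $i\ge2$ and $j\ge a-i$. It also shows that $h^1(\mathcal K(j))$ decreases strictly for $j\ge a$ until it vanishes. Since $h^1(\mathcal K(a))\le h^0(\mathcal G(a))$, the sheaf $\mathcal K$ is bounded. Long exact sequences then treat the image and the cokernel.

In particular, bounded sheaves on $T$ have presentations by bounded sums of bounded twists of $\mathcal O_T$. This gives the claims for $\otimes$ and $\mathcal Hom$. The claim for products is the Künneth formula.

Finally, resolve a bounded sheaf $\mathcal H$ on $\mathbb P^N\times\mathbb P^N$ by sheaves $\mathcal E_j=\mathcal O(-a_j,-a_j)^{\oplus k_j}$ with $a_j>0$. We can choose $a_j,k_j$ bounded for $j\le N+1$. For a projection $p$, only $R^Np_*\mathcal E_j$ can be nonzero. So $R^{N-j}p_*\mathcal H$ is the $j$-th homology of the complex $R^Np_*\mathcal E_\bullet$, whose relevant terms are bounded. ∎

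If $I\subset\mathcal O_T$ is a bounded ideal and $j$ is bounded, then $I^j$ is bounded. Indeed, if $I(a)$ is globally generated, then $I^j(ja)$ is generated by at most $h^0(\mathcal O_T(ja))$ sections.

For a variety $Q$, we write $\omega_Q$ for the direct image of the canonical bundle of a resolution.

**Lemma A.2.** *If $Q\subset T$ is a subvariety of bounded degree, then $\omega_Q$ and $\mathcal O_Q$ are bounded.*

*Proof.* Let $j=\dim Q$, and let $\mathcal O_T(a)$ be very ample with $a$ bounded. A general projection maps $Q$ birationally onto a hypersurface of bounded degree in $\mathbb P^{j+1}$. The direct image of $\omega_Q$ lies in the dualizing sheaf of this hypersurface. This bounds $h^0(\omega_Q(a(j+1)))$. By Kawamata–Viehweg vanishing $\omega_Q$ is $(j+1)$-regular, so it is bounded. Finally, $\mathcal O_Q$ is the image of $\mathcal O_T\to\mathcal Hom(\omega_Q,\omega_Q)$. ∎

**Lemma A.3.** *A bounded sheaf $\mathcal G$ on $T$ has a filtration of bounded length whose quotients have the form $\omega_Q(-a)$. Here $Q\subset T$ is a subvariety of bounded degree, and $a\ge0$ is bounded.*

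*Proof.* We use induction on the dimension of the support. The Hilbert polynomial of $\mathcal G$ takes bounded values at $N+1$ consecutive bounded integers, so its leading coefficient is bounded. This bounds the number and the degrees of the top-dimensional components $Q_i$ of the support. It also bounds the largest length $l$ of $\mathcal G$ at their generic points.

The ideal $I$ of $\bigcup Q_i$ is bounded by Lemmas A.1 and A.2. So the sheaves $I^j\mathcal G$ with $j\le l$ are bounded, and $I^l\mathcal G$ has support of smaller dimension.

Put $\mathcal G_j=I^j\mathcal G/I^{j+1}\mathcal G$. For a bounded $a$, all the sheaves $\mathcal Hom(\omega_{Q_i},\mathcal G_j)(a)$ are globally generated. So there is a map
$$\bigoplus_i\omega_{Q_i}(-a)^{\oplus\rho_i}\to\mathcal G_j,\qquad\rho_i\le l,$$
that is an isomorphism at the generic points of the $Q_i$. It is injective, and its cokernel is bounded with support of smaller dimension. Apply the induction hypothesis to these cokernels and to $I^l\mathcal G$. ∎

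**Corollary A.4.** *Let $\mathcal G$ be a bounded sheaf and $L$ a bounded nef line bundle on $T$.*

*(i) The irreducible components of $T$ are bounded in number and degree. A bounded power of the nilradical of $T$ is zero.*

*(ii) For all $a$ above a bounded threshold, $H^i(\mathcal G(a)\otimes L^m)=0$ for all $i>0$ and $m\ge0$. For bounded such $a$, the function $h^0(\mathcal G(a)\otimes L^m)$ of $m\ge0$ is a polynomial with bounded coefficients.*

*(iii) The sheaf $\mathcal G\otimes L^m$ is bounded for every bounded $m\in\mathbb Z$.*

*Proof.* Part (i) follows from Lemma A.3 applied to $\mathcal O_T$. The vanishing in (ii) follows from Lemma A.3 and Kawamata–Viehweg vanishing. The function in (ii) is then an Euler characteristic, so it is a polynomial of degree at most $N$. Its values at $0,\dots,N$ are bounded by Lemma A.1. Part (iii) follows from (ii) for $m\ge0$. For $m<0$ use $\mathcal G\otimes L^m=\mathcal Hom(L^{-m},\mathcal G)$. ∎
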